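\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Ball}{Ball}
\DeclareMathOperator{\LP}{LP}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\host}{host}
\DeclareMathOperator*{\E}{\mathbf{E}}

\title{Constant Approximation Algorithms for Minimum Load Clustering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The usual center-based clustering objectives measure how well the points are served. In many settings the cost of service falls on the centers instead, and a good clustering is one in which no center is overloaded.

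We study minimum load $k$-clustering, also known as minimum-load $k$-facility location and as min-max star cover. The task is to open $k$ facilities in a metric space and to assign the clients to them so as to minimize the largest load, where the load of a facility is the total distance to its clients. For general metrics, the best published approximation ratio that we know of is $O(k)$, and constant ratios were obtained by opening more than $k$ facilities. We give a deterministic polynomial time $O(1)$-approximation which opens at most $k$ facilities. The same constant holds for every monotone symmetric norm of the vector of loads, and the result extends to any fixed power of the distances.

Our algorithm treats a fractional solution as an instance of minimum size clustering. It gathers the fractionally open facilities into cells of mass almost one, moving each facility by no more than a constant times its own near neighbor radius. It then closes enough cells to meet the budget $k$, guided by new valid inequalities which describe where the clients of an empty cell can go.
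\end{abstract}

\section{Introduction}
Choosing $k$ centers in a metric space and assigning each point to one of them is among the most studied tasks in approximation algorithms. Both standard objectives, the largest distance ($k$-center) and the total distance ($k$-median), have long been approximable within a constant~\cite{HS85,CGTS02}. Neither of them controls how the work is divided among the centers. A $k$-median solution, for instance, may place nearly all of its cost on a single center.

The \emph{minimum load} objective addresses this directly: it minimizes the largest total distance served by one center. Even, Garg, K\"onemann, Ravi and Sinha~\cite{EGKRS04} and Arkin, Hassin and Levin~\cite{AHL06} studied it under the name min-max star cover. They obtained constant load ratios with a constant factor more than $k$ centers. Gamlath and Grinberg~\cite{GG19} allowed separate sets of facilities and clients, and obtained load ratio $O(1/\epsilon^2)$ with $(1+\epsilon)k$ centers.

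Much less is known when the budget $k$ must be respected. Ahmadian, Behsaz, Friggstad, Jorati, Salavatipour and Swamy~\cite{ABFJSS18} gave a polynomial time approximation scheme for line metrics and a quasi-polynomial one for trees. They also showed that a configuration LP and multi-swap local search both have unbounded gaps, and they left the approximability in general metrics open. A $(3+\epsilon)$-approximation is known in time exponential in $k$~\cite{BFGPS22}. In polynomial time, any constant approximation for $k$-median is an $O(k)$-approximation, and to our knowledge no better ratio has been published. Herold, Kipouridis and Spoerhase~\cite{HKS25a,HKS25b} placed the problem in a family of cluster-aware norm objectives and extended the ratio $O(k)$ to that whole family.

In this paper we show that minimum load clustering has a constant approximation in every metric. Our starting point is the algorithm of Epasto, Mahdian, Mirrokni and Zhong~\cite{EMMZ22} for a different problem, $r$-gather, in which every cluster must contain at least $r$ points.

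\medskip
\noindent{\bf Application: balancing the work of depots.} Suppose that $k$ depots each send one vehicle, which makes a separate round trip to every assigned customer. The time at which the last vehicle finishes is twice the maximum load. The number of depots is a hard limit here, so a solution with extra centers cannot be used. A planner who wants to trade the finishing time against the total mileage can use an intermediate norm of the loads, such as $\ell_2$. Our result covers all of these choices.

\subsection{The Model}
The input consists of a set $F$ of facilities, a set $C$ of $n\ge1$ clients, an integer $k\in\{1,\dots,|F|\}$, and a table of rational distances $d$ on $F\cup C$. The distances are symmetric and obey the triangle inequality. Distinct points may be at distance zero. We fix an integer $p\geq 1$ and let $c_{ij}=d(i,j)^p$. The classical problem has $p=1$.

A \emph{solution} is a set $S\subseteq F$ with $|S|\le k$, together with an assignment $\tau:C\to S$. Each facility can be opened only once. The variant which allows repeated openings reduces to this one by making $k$ copies of each facility. The \emph{load} of $i\in S$ is $\sum_{j:\tau(j)=i}c_{ij}$. The \emph{load vector} lists the loads and is padded with zeros to length $k$.

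\subsection{Problems and Our Results}
\paragraph{Minimum load $k$-clustering.} The goal is to minimize the largest entry of the load vector.

\begin{theorem}[Minimum load, special case of Theorem~\ref{thm:norm}]
There is a deterministic polynomial time $O(1)$-approximation algorithm for minimum load $k$-clustering in general metrics. It opens at most $k$ facilities.
\end{theorem}

A constant is the best possible order unless $\mathrm{P}=\mathrm{NP}$. Indeed, take an instance of exact cover by $3$-sets with $3k$ elements. Make the sets facilities and the elements clients. Put a set at distance $1$ from its elements and at distance $3$ from the others, and let all remaining distances be $2$. The optimal load is $3$ if an exact cover exists and at least $4$ otherwise.

\paragraph{Minimum norm of the loads.} A norm $g$ on $\mathbb{R}^k$ is \emph{monotone} if $g(x)\le g(x')$ whenever $0\le x\le x'$, and \emph{symmetric} if it is invariant under permutations of the coordinates. The goal is to minimize $g$ of the load vector. For $p=1$ this ranges from $k$-median ($g=\ell_1$) to minimum load ($g=\ell_\infty$). Throughout, we set
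\[
\gamma_p=2.1\cdot10^6\cdot45^p .
\]

\begin{theorem}[Minimum norm, restatement of Theorem~\ref{thm:norm}]
For every monotone symmetric norm $g$ given by an evaluation oracle, a deterministic polynomial time algorithm finds a solution whose load vector has $g$-norm at most $\gamma_p$ times the optimum.
\end{theorem}

The case $p=2$, $g=\ell_\infty$ is the minimum load version of $k$-means with a given set of candidate centers. The norm is consulted only in the last step, to choose from a list which does not depend on it. Let $\Top_\ell(x)$ denote the sum of the $\ell$ largest entries of $x$.

\begin{theorem}[One list for all norms, restatement of Theorem~\ref{thm:list}]
A deterministic polynomial time algorithm computes a list of solutions with the following property. For every solution, with load vector $L^*$, some solution in the list has a load vector $L$ with $\Top_\ell(L)\le\gamma_p\cdot\Top_\ell(L^*)$ for all $\ell\in\{1,\dots,k\}$.
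\end{theorem}

The constant is large and we have not tried to optimize it. We also do not treat objectives which apply an arbitrary norm inside each cluster.

\subsection{Our Algorithms and Techniques}
For this overview let $p=1$, and suppose that the optimal maximum load is $1$. The natural LP opens facility $i$ to an extent $y_i$ and allows it load $y_i$. Its integrality gap is at least $k$. To see this, let $k$ be odd and take $(k+1)/2$ far-apart pairs of sites. The two sites of a pair are at distance $1$, and every site holds one facility and $k$ clients. The LP opens every facility to the extent $k/(k+1)$ and sends a $1/(k+1)$ fraction of each client to the partner site. An integral solution leaves some site without a facility and has load at least $k$.

\paragraph{Gathering the facilities.} The key idea of~\cite{EMMZ22} is to measure each point by the distance to its $r$-th nearest neighbor. Centers whose neighborhoods are mutually exclusive and cover the input then give clusters of size at least $r$. Their Algorithm~3 makes this guarantee pointwise: every point is within a constant times \emph{its own} radius of its center.

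We apply this idea to the facilities, weighted by $y$, with $r=15/16$. The result is a partition of $F$ into cells of mass at least $15/16$. The pointwise guarantee is what controls the loads. Every client sends at least $1/16$ of its fractional assignment to facilities whose radius is at most twice their distance from that client. We keep only this part and scale it up. Each facility can then be moved within its cell while all of its distances grow by a constant factor. One open facility per cell, and a few more in heavy cells, now suffice.

\paragraph{Closing cells.} A cell of mass below $1$ receives a whole facility, so the budget may be exceeded and some cells must be closed again. The clients far from a closed cell can move to a nearby backup cell. The clients close to it may be so numerous that they have to be spread over many facilities. As the example shows, the natural LP does not certify that this is possible.

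We add inequalities which do. In an integral solution, call one open facility of each nonempty cell its \emph{leader}. Call the other open facilities \emph{extra}. For an empty cell there are three possibilities.
\begin{enumerate}
\item Its nearby clients are cheap enough to go to its backup together.
\item At least half of them are spread over leaders, and each leader takes load at most $1$.
\item They use up the capacity of many extra facilities.
\end{enumerate}
The third case can occur only once per $64$ extra facilities. Since our rounding saves a constant fraction of the extra mass, it can afford to leave these cells open. In the first two cases, a cell that is empty with probability $z$ places expected load $O(z)$ on any one host. This is the inequality that the natural LP misses.

It follows that closing a single cell never overloads a host. Moreover, as every cell has mass at least $15/16$, we only need to close each cell with a small probability. So we can sample twice as many cells as we need and discard those that meet congestion. The new inequalities depend on the cells, so we generate them within the ellipsoid method.

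\paragraph{Other norms.} We guess, roughly, how many facilities have a load of each order of magnitude. Each magnitude contributes one more shared resource to the sampling step, and the rest of the argument is unchanged. We prove this general version directly. A reader interested only in the maximum load may assume throughout that there is one magnitude.

\paragraph{Ideas from earlier work.} The greedy choice of separated centers also goes back to LP filtering~\cite{LV92,CGTS02}. Nearest centers serve as backups in~\cite{CGTS02}, and degrees are reduced by linking siblings in~\cite{BFRS15}. Rounding inside the ellipsoid method is due to~\cite{CFLP00}. For capacitated $k$-median, Li~\cite{Li17} and Demirci and Li~\cite{DL16} used it with inequalities that condition on the open facilities of a set. Sampling with alterations is standard for packing problems~\cite{BKNS12}. Our treatment of norms in Lemmas~\ref{lem:profiles} and~\ref{lem:assign} follows Chakrabarty and Swamy~\cite{CS19a,CS19b}. What is new here is the system of inequalities in Section~\ref{sec:ext} and its combination with the gathering step.

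\subsection{Outline of the Paper}
Section~\ref{sec:prelim} fixes notation and states the tools we use. Section~\ref{sec:gather} gathers the facilities into cells, and Section~\ref{sec:close} closes some of the cells. Section~\ref{sec:all} combines the two steps into the final algorithms. Two routine lemmas are proved in the appendices.

\section{Further Notation and Preliminaries}\label{sec:prelim}
We write $[m]=\{1,\dots,m\}$ and $y(U)=\sum_{i\in U}y_i$. For $i\in F$, let $\Ball(i,R)=\{i'\in F\mid d(i,i')\le R\}$. Ties are broken by a fixed order on $F$ unless we say otherwise. If a nonnegative vector has fewer than $\ell$ entries, then $\Top_\ell$ is the sum of all of them. We use three known results.

\begin{fact}[{Ky Fan dominance, see \cite[Chapter IV]{Bha97} and \cite{CS19a}}]\label{fac:fan}
If $x,x'\in\mathbb{R}^k_{\ge0}$ satisfy $\Top_\ell(x)\le\Top_\ell(x')$ for all $\ell\in[k]$, then $g(x)\le g(x')$ for every monotone symmetric norm $g$.
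\end{fact}

\begin{theorem}[\cite{LST90,ST93}]\label{thm:gap}
Let $\xi_{ij}\ge0$ satisfy $\sum_{i\in S}\xi_{ij}=1$ for every $j\in C$. One can compute in polynomial time an assignment $\tau:C\to S$ with $\xi_{\tau(j)j}>0$ for all $j$, such that the load of each $i\in S$, not counting its most expensive client, is at most $\sum_jc_{ij}\xi_{ij}$.
\end{theorem}

\begin{theorem}[{\cite[Chapter 6]{GLS88}}]\label{thm:ellipsoid}
Let $Q\subseteq\mathbb{R}^N$ be a polyhedron described by inequalities of encoding length at most $M$ each. Given a separation oracle for $Q$, one can find a point of $Q$ or determine that $Q$ is empty, in time and with a number of oracle calls polynomial in $N$ and $M$.
\end{theorem}

\begin{definition}[Profile]
A profile $\Pi$ consists of capacities $T_1,\dots,T_A>0$ and positive integers $k_1,\dots,k_A$. A solution \emph{fits} $\Pi$ if its open facilities can be given classes in $[A]$ so that, for each $a$, at most $k_a$ facilities have class $a$ and each of them has load at most $T_a$. We define
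\[
B_\ell(\Pi)=\sum_{a\in[A]}T_a\cdot\min(\ell,k_a).
\]
\end{definition}

\begin{lemma}\label{lem:profiles}
One can list polynomially many profiles in polynomial time, such that every solution with a nonzero load vector $L^*$ fits a listed profile $\Pi$ with $B_\ell(\Pi)\le10\cdot\Top_\ell(L^*)$ for all $\ell\in[k]$.
\end{lemma}

\begin{definition}[$\kappa$-bounded fractional assignment]\label{def:bounded}
Fix a profile $\Pi$ and a set $S\subseteq F$. A fractional assignment to $S$ consists of numbers $\xi_{ija}\ge0$, for $i\in S$, $j\in C$ and $a\in[A]$, with $\sum_{i,a}\xi_{ija}=1$ for each $j$. It is \emph{$\kappa$-bounded} if for every $a\in[A]$,
\begin{enumerate}
\item $c_{ij}\le\kappa T_a$ whenever $\xi_{ija}>0$,
\item $\sum_jc_{ij}\xi_{ija}\le\kappa T_a$ for each $i\in S$,
\item $\sum_{i,j}c_{ij}\xi_{ija}\le\kappa T_ak_a$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:assign}
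Given a $\kappa$-bounded fractional assignment to $S$, where $|S|\le k$, one can compute in polynomial time an assignment $\tau:C\to S$ whose load vector $L$ satisfies $\Top_\ell(L)\le4\kappa B_\ell(\Pi)$ for all $\ell\in[k]$.
\end{lemma}

Lemma~\ref{lem:profiles} is proved in Appendix~\ref{app:profiles} and Lemma~\ref{lem:assign} in Appendix~\ref{app:assign}. In the next two sections the profile $\Pi$ is fixed.

\section{Gathering Facilities via Near Neighbors}\label{sec:gather}

\subsection{The Basic Relaxation}
The variable $y_{ia}\geq 0$ indicates that $i$ is open with class $a$. The variable $x_{ija}\geq 0$ indicates that, in addition, $j$ is assigned to $i$. We write $y_i=\sum_ay_{ia}$. The relaxation $\LP(\Pi)$ has the following constraints, for all $i\in F$, $j\in C$ and $a\in[A]$:
\begin{align*}
&\sum_{i',a'}x_{i'ja'}=1, && x_{ija}\le y_{ia}, && x_{ija}=0\text{ if }c_{ij}>T_a,\\
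&\sum_{j'}c_{ij'}x_{ij'a}\le T_ay_{ia}, && \sum_{i'}y_{i'a}\le k_a, && y_i\le1,\qquad y(F)\le k.
\end{align*}
Every solution that fits $\Pi$ gives an integral point of $\LP(\Pi)$. Every point of $\LP(\Pi)$ has $y(F)\ge1$.

\subsection{Gathering with Pointwise Guarantees}
Let $(x,y)\in\LP(\Pi)$. The \emph{near neighbor radius} of $i\in F$ is
\[
\rho(i)=\min\{R\ge0\mid y(\Ball(i,R))\ge15/16\}.
\]
Algorithm~\ref{alg:gather} uses these radii to partition $F$.

\begin{algorithm}[h]
\small
\caption{Gathering the Facilities}\label{alg:gather}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} A point $(x,y)\in\LP(\Pi)$.
\STATE Let $V\gets\emptyset$. Scan $F$ in nondecreasing order of $\rho$, and add $i$ to $V$ if $d(i,v)>2\rho(i)$ for all $v\in V$.
\STATE Put each facility in the \emph{cell} $U_v$ of its nearest \emph{center} $v\in V$. Let $m_v=y(U_v)$ and $s_v=\lceil m_v/4\rceil$.
\FOR{each $v\in V$}
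\STATE List $U_v$ as $i_1=v,i_2,i_3,\dots$ in nondecreasing order of distance from $v$. Let $S_v=\{i_1,\dots,i_{s_v}\}$.
\STATE For each $i_h$ with $y_{i_h}>0$, let $Y_h=\sum_{h'<h}y_{i_{h'}}$ and $\varphi(i_h)=i_{1+\lfloor Y_h/4\rfloor}$.
\ENDFOR
\STATE Return $V$, the cells, the sets $S_v$ and the map $\varphi$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Minimum mass and pointwise distance]\label{lem:cells}
Distinct centers are at positive distance. For every $v\in V$ we have $m_v\ge15/16$, and $d(i,v)\le2\rho(i)$ for all $i\in U_v$.
\end{lemma}
\begin{proof}
By the order of the scan, distinct centers $u,v$ satisfy $d(u,v)>2\max(\rho(u),\rho(v))\ge0$. If $i\in\Ball(v,\rho(v))$ and $u\ne v$ is a center, then $d(i,u)>\rho(v)\ge d(i,v)$. Hence $\Ball(v,\rho(v))\subseteq U_v$, which gives the bound on $m_v$. Every facility $i$ is either a center or was rejected because of a center within distance $2\rho(i)$. So its nearest center is within that distance.
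\end{proof}

\begin{lemma}\label{lem:phi}
For $i\in U_v$ with $y_i>0$, we have $\varphi(i)\in S_v$ and $d(\varphi(i),v)\le d(i,v)$. Also $y(\varphi^{-1}(i'))\le5$ for every $i'\in S_v$.
\end{lemma}
\begin{proof}
Since $0<m_v\le|U_v|$, the set $S_v$ is well defined and contains $v$. Let $i=i_h$. From $Y_h<m_v$ we get $1+\lfloor Y_h/4\rfloor\le s_v$. From $Y_h\le h-1$ we get $1+\lfloor Y_h/4\rfloor\le h$. These are the first two claims. The facilities with a common image are consecutive among those with positive mass, and their values $Y_h$ lie in an interval of length $4$. The last of them has mass at most $1$, so their total mass is at most $5$.
\end{proof}

Call a pair $(i,j)\in F\times C$ \emph{far} if $\rho(i)\le2d(i,j)$. Let $\sigma_j$ be the sum of $x_{ija}$ over all $a$ and all $i$ such that $(i,j)$ is far.

\begin{lemma}\label{lem:far}
Every client has $\sigma_j\ge1/16$. If $(i,j)$ is far and $i\in U_v$ has $y_i>0$, then $d(j,v)\le5d(i,j)$ and $d(j,\varphi(i))\le9d(i,j)$.
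\end{lemma}
\begin{proof}
Let $W$ be the set of facilities $i$ for which $(i,j)$ is not far. If $W=\emptyset$ then $\sigma_j=1$. Otherwise let $i^*$ be a member of $W$ farthest from $j$. Then $W\subseteq\Ball(i^*,2d(i^*,j))$, and the radius of this ball is less than $\rho(i^*)$. Therefore $1-\sigma_j\le y(W)<15/16$.

For a far pair, Lemmas~\ref{lem:cells} and~\ref{lem:phi} give $d(\varphi(i),v)\le d(i,v)\le2\rho(i)\le4d(i,j)$. The triangle inequality gives both distance bounds.
\end{proof}

\subsection{Backups and Dependent Clients}\label{sec:backup}
The definitions in this subsection apply to any \emph{center set}, by which we mean a set $V\subseteq F$ of at least two facilities at pairwise positive distances. Its cells $U_v$ are defined by nearest centers, as in Algorithm~\ref{alg:gather}. For $v\in V$, let $\nu(v)$ be the nearest other center, and let
\[
\Delta_v=d(v,\nu(v)),\qquad D_v=\{j\in C\mid d(j,v)<\Delta_v/4\},\qquad w_v=|D_v|.
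\]
We call the clients in $D_v$ the \emph{dependents} of $v$. For each $u\in V$, list the centers $v$ with $\nu(v)=u$ as $v_1,v_2,\dots$ in nondecreasing order of $\Delta_v$. Define the \emph{backups} $b(v_1)=u$ and $b(v_h)=v_{h-1}$ for $h\ge2$.

\begin{lemma}\label{lem:backup}
For every center set $V$ and every $v\in V$:
\begin{enumerate}
\item $b(v)\ne v$, $d(v,b(v))\le2\Delta_v$, and $|b^{-1}(v)|\le2$.
\item If $u\in V\setminus\{v\}$, then $D_u\cap D_v=\emptyset$, and $d(i,j)\ge d(u,v)/4$ for all $i\in U_u$ and $j\in D_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $d(v_1,u)=\Delta_{v_1}$ and $d(v_h,v_{h-1})\le\Delta_{v_h}+\Delta_{v_{h-1}}\le2\Delta_{v_h}$. A center can be the backup only of the first member of its own list and of its successor in the list that contains it. This proves the first part.

For the second part, note that $\Delta_u,\Delta_v\le d(u,v)$. A common dependent would give $d(u,v)<d(u,v)/2$. If $i\in U_u$, then $d(u,v)\le d(u,i)+d(i,v)\le2d(i,v)$. Thus $d(i,j)\ge d(u,v)/2-\Delta_v/4\ge d(u,v)/4$.
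\end{proof}

\section{Closing Cells}\label{sec:close}
Opening all of the sets $S_v$ may exceed the budget. In this section we show how to close enough cells to repair this.

\subsection{The Extended Relaxation}\label{sec:ext}
Let $V$ be a center set. Put $\theta_{vu}=d(u,v)^p$ and $\Lambda=258\cdot8^p$. For a given vector $y$, the system $\Ext(V,y)$ has nonnegative unknowns $z_v$, $q_v$ and $f_{vua}$, where $u,v\in V$ and $a\in[A]$. Informally, $z_v+q_v$ is the probability that the cell of $v$ is empty. The part $z_v$ is the probability that, in addition, its dependents can be spread over other centers, and $f_{vua}$ is the expected number of them sent to $u$ in class $a$.

We fix $f_{vua}=0$ if $u=v$ or $\theta_{vu}>\Lambda T_a$, and we abbreviate
\[
e_v=y(U_v)-1+z_v+q_v .
\]
The constraints, for all values of the free indices, are
\begin{align}
&\sum_{u,a}f_{vua}=w_vz_v, \label{eq:demand}\\
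&\theta_{vu}f_{vua}\le\Lambda T_az_v, &&\sum_v\theta_{vu}f_{vua}\le\Lambda T_a, \label{eq:host}\\
&\sum_u\theta_{vu}f_{vua}\le\Lambda T_ak_az_v, &&\sum_{v,u}\theta_{vu}f_{vua}\le\Lambda T_ak_a, \label{eq:class}\\
&z_v+q_v\le1,\qquad e_v\ge0, &&64\sum_vq_v\le\sum_ve_v. \label{eq:extra}
\end{align}

\begin{lemma}[Validity]\label{lem:valid}
Let $(x,y)$ be the integral point of a solution $(S,\tau)$ that fits $\Pi$. Then $\Ext(V,y)$ is feasible for every center set $V$.
\end{lemma}
\begin{proof}
Call a cell \emph{empty} if it contains no facility of $S$. In each nonempty cell choose one facility of $S$ as its \emph{leader}. Call all other facilities of $S$ \emph{extra}.

Let $U_v$ be empty and let $j\in D_v$. The facility $\tau(j)$ lies in a cell $U_u$ with $u\ne v$ and has some class $a$, which we also call the class of $j$. By Lemma~\ref{lem:backup},
\begin{equation}\label{eq:lower}
c_{\tau(j)j}\ge(d(u,v)/4)^p\ge(\Delta_v/4)^p .
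\end{equation}
We give $j$ one of three types.
\begin{itemize}
\item Type 1: $\tau(j)$ is a leader. The \emph{target} of $j$ is $u$.
\item Type 2: $\tau(j)$ is extra and $w_v(\Delta_v/4)^p\le128T_a$. The \emph{target} of $j$ is $b(v)$.
\item Type 3: $\tau(j)$ is extra and $w_v(\Delta_v/4)^p>128T_a$.
\end{itemize}
For an empty cell, set $(z_v,q_v)=(0,1)$ if more than $w_v/2$ dependents have type 3, and $(z_v,q_v)=(1,0)$ otherwise. For a nonempty cell, set $z_v=q_v=0$.

We first check \eqref{eq:extra}. With these values, $e_v$ is the number of extra facilities in $U_v$. Charge each client of type 3 the amount $c_{\tau(j)j}/T_a$, where $a$ is its class. The clients of any one extra facility are charged at most $1$ in total. By \eqref{eq:lower}, a dependent of $v$ of type 3 is charged more than $128/w_v$. So the dependents of a center with $q_v=1$ are charged more than $64$. The sets $D_v$ are disjoint, hence $64\sum_vq_v\le\sum_ve_v$.

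Now we define $f$. If $z_v=0$ or $w_v=0$, let all $f_{vua}$ be zero. Otherwise, share a total weight of $w_v$ equally among the dependents of $v$ of types 1 and 2. Each receives weight at most $2$. Let $f_{vua}$ be the weight of those with target $u$ and class $a$. Then \eqref{eq:demand} holds.

Consider a weighted dependent $j$ of $v$ with $\tau(j)\in U_u$, class $a$ and target $u'$. For both types we have $u'\ne v$ and $d(v,u')\le2d(u,v)$. By \eqref{eq:lower},
\begin{equation}\label{eq:target}
\theta_{vu'}\le8^pc_{\tau(j)j}\le8^pT_a .
\end{equation}
So no variable that is fixed to zero receives weight. The facilities of class $a$ have total load at most $T_ak_a$. Thus \eqref{eq:target} gives $\sum_{v,u}\theta_{vu}f_{vua}\le2\cdot8^pT_ak_a$, which implies the second inequality of \eqref{eq:class}.

Next fix $u$ and $a$, and consider $\sum_v\theta_{vu}f_{vua}$. The clients of type 1 which contribute to this sum are all served by the leader of $U_u$. If there are any, then that leader has class $a$, so by \eqref{eq:target} they contribute at most $2\cdot8^pT_a$. The clients of type 2 which contribute are dependents of the at most two centers $v$ with $b(v)=u$. If such a center contributes any, then it contributes at most $w_v(2\Delta_v)^p\le128\cdot8^pT_a$. The sum is therefore at most $258\cdot8^pT_a$, which is the second inequality of \eqref{eq:host}.

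Finally, the first inequalities of \eqref{eq:host} and \eqref{eq:class} follow from the second ones if $z_v=1$. They are trivial if $z_v=0$.
\end{proof}

\subsection{Selecting the Cells to Close}\label{sec:select}
For the rest of this section, let $(x,y)\in\LP(\Pi)$ and let $V$ be the set returned by Algorithm~\ref{alg:gather}. Assume that $|V|\ge2$ and that $(z,q,f)$ is a solution of $\Ext(V,y)$. The \emph{candidates} for closing are
\[
N=\{v\in V\mid m_v\le4\text{ and }z_v>0\}.
\]
Every candidate has $S_v=\{v\}$. Let $t_v=\min(z_v,1/8)$ for $v\in N$, and let $t_v=0$ otherwise. We first show that it suffices to close $\sum_vt_v$ cells.

\begin{lemma}\label{lem:count}
$\sum_{v\in V}(s_v-t_v)\le k$.
\end{lemma}
\begin{proof}
By \eqref{eq:extra} we have $0\le e_v\le m_v$. We claim that for every $v$,
\[
s_v-t_v\le m_v-e_v/64+q_v .
\]
If $m_v>4$, then $s_v\le m_v/4+1\le m_v/2\le m_v-e_v/2$. If $m_v\le4$ and $z_v\le1/8$, then $s_v-t_v=1-z_v=m_v-e_v+q_v$. If $m_v\le4$ and $z_v>1/8$, then Lemma~\ref{lem:cells} and $e_v\le4$ give $s_v-t_v=7/8\le m_v-1/16\le m_v-e_v/64$. This proves the claim. Now sum it over $v$, and use $\sum_vm_v\le k$ and the last inequality of \eqref{eq:extra}.
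\end{proof}

For $v\in N$, define
\[
\pi_v(u,a)=\frac{f_{vua}}{w_vz_v},\qquad
\alpha_v(u,a)=\frac{\theta_{vu}f_{vua}}{\Lambda T_az_v},\qquad
\beta_v(a)=\frac1{k_a}\sum_u\alpha_v(u,a),
\]
with $\pi_v=0$ if $w_v=0$. When $w_v\ge1$, \eqref{eq:demand} says that $\pi_v$ is a probability distribution. The number $\alpha_v(u,a)$ measures how much closing $v$ would use the host $u$ in class $a$, and $\beta_v(a)$ measures how much it would use class $a$ overall. By \eqref{eq:host} and \eqref{eq:class},
\begin{equation}\label{eq:usage}
\alpha_v(u,a)\le1,\qquad\beta_v(a)\le1,\qquad\sum_{v\in N}z_v\alpha_v(u,a)\le1,\qquad\sum_{v\in N}z_v\beta_v(a)\le1 .
\end{equation}
For $X\subseteq N$ and $v\in N$, define the congestion that the other members of $X$ cause for $v$, and its average:
\[
H^X_v(u,a)=\sum_{v'\in X\setminus\{v\}}\big(\alpha_{v'}(u,a)+\beta_{v'}(a)\big),\qquad
\overline H^X_v=\sum_{u,a}\pi_v(u,a)H^X_v(u,a).
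\]
Finally, let
\[
\Phi(X)=\sum_{v\in X}\Big(1-\mathbf 1[b(v)\in X]-\overline H^X_v/16\Big).
\]
The selection procedure is Algorithm~\ref{alg:select}.

\begin{algorithm}[h]
\small
\caption{Selecting the Cells to Close}\label{alg:select}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} The output of Algorithm~\ref{alg:gather} and a solution $(z,q,f)$ of $\Ext(V,y)$.
\STATE Consider a random set which contains each $v\in N$ independently with probability $2t_v$. By the method of conditional expectations, find $X\subseteq N$ with $\Phi(X)\ge\E[\Phi]$.
\STATE Let $Z=\{v\in X\mid b(v)\notin X\text{ and }\overline H^X_v\le16\}$.
\STATE For each $v\in Z$, let $G_v=\{(u,a)\mid\pi_v(u,a)>0\text{ and }H^X_v(u,a)\le32\}$.
\STATE Return $Z$ and the sets $G_v$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Correctness of Algorithm~\ref{alg:select}]\label{lem:select}
Algorithm~\ref{alg:select} runs in deterministic polynomial time. Its output satisfies:
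\begin{enumerate}
\item $|Z|\ge\sum_vt_v$, and $b(v)\notin Z$ for all $v\in Z$.
\item $\pi_v(G_v)\ge1/2$ for every $v\in Z$ with $w_v\ge1$.
\item For each $(u,a)$, the sum of $\alpha_v(u,a)$ over the $v\in Z$ with $(u,a)\in G_v$ is at most $33$.
\item For each $a$, the sum of $\beta_v(a)$ over the $v\in Z$ for which $G_v$ contains a pair of class $a$ is at most $33$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $b(v)\ne v$ and $H^X_v$ omits $v$, the function $\Phi$ is a multilinear polynomial of degree two in the indicator vector of $X$. So its conditional expectations can be computed exactly in polynomial time.

For the random set, $\Pr[b(v)\in X]\le1/4$. By \eqref{eq:usage} and $t_{v'}\le z_{v'}$, each $H^X_v(u,a)$ has expectation at most $4$, and hence so does $\overline H^X_v$. Both the event $b(v)\in X$ and the variable $\overline H^X_v$ are independent of the event $v\in X$. Therefore
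\[
\E[\Phi]\ge\sum_{v\in N}2t_v\Big(1-\frac14-\frac4{16}\Big)=\sum_vt_v .
\]
In $\Phi(X)$, the term of $v$ is at most $1$ if $v\in Z$, and at most $0$ if $v\in X\setminus Z$. Thus $|Z|\ge\Phi(X)\geq\sum_v t_v$. The statement about backups follows from $Z\subseteq X$.

The second part is Markov's inequality for the distribution $\pi_v$, as $\overline H^X_v\le16$.

For the last two parts, suppose that $(u,a)\in G_v$ for some $v\in Z$. Then $H^X_v(u,a)\le32$, and $\alpha_v(u,a),\beta_v(a)\le1$ by \eqref{eq:usage}. Hence $\sum_{v'\in X}\alpha_{v'}(u,a)\le33$ and $\sum_{v'\in X}\beta_{v'}(a)\le33$. If there is no such $v$, then the sum in question is empty.
\end{proof}

\subsection{Assigning the Clients}
We open
\[
S=\bigcup_{v\in V\setminus Z}S_v .
\]
By Lemmas~\ref{lem:count} and~\ref{lem:select}, $|S|=\sum_vs_v-|Z|\le k$. For $u\in V$, let $\host(u)=u$ if $u\notin Z$, and let $\host(u)=b(u)$ if $u\in Z$. In both cases $\host(u)$ is a center outside $Z$, so it is open. Algorithm~\ref{alg:route} builds a fractional assignment to $S$.

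\begin{algorithm}[h]
\small
\caption{Fractional Assignment}\label{alg:route}
\begin{algorithmic}[1]
\STATE {\bfseries Input:} The point $(x,y)$ and the outputs of Algorithms~\ref{alg:gather} and~\ref{alg:select}. Initialize $\xi\gets0$.
\STATE For $i\in U_v$ with $y_i>0$, let $\psi(i)=\varphi(i)$ if $v\notin Z$, and let $\psi(i)=b(v)$ if $v\in Z$.
\STATE For each client $j\notin\bigcup_{v\in Z}D_v$, each far pair $(i,j)$ and each $a$ with $x_{ija}>0$, add $x_{ija}/\sigma_j$ to $\xi_{\psi(i),j,a}$.\label{line:base}
\STATE For each $v\in Z$, each $j\in D_v$ and each $(u,a)\in G_v$, add $\pi_v(u,a)/\pi_v(G_v)$ to $\xi_{\host(u),j,a}$.\label{line:dep}
\STATE Return $\xi$.
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Correctness of Algorithm~\ref{alg:route}]\label{lem:route}
The output $\xi$ is a $\kappa$-bounded fractional assignment to $S$, where $\kappa=52000\cdot45^p$.
\end{lemma}
\begin{proof}
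The sets $D_v$ are disjoint, so each client is handled exactly once and receives a total of $1$. We bound the contributions of the two lines to the three conditions of Definition~\ref{def:bounded}. Fix a class $a$.

Consider line~\ref{line:base} and a far pair $(i,j)$ used there, with $i\in U_v$. If $v\notin Z$, then $d(j,\psi(i))\le9d(i,j)$ by Lemma~\ref{lem:far}. If $v\in Z$, then $j\notin D_v$, so $\Delta_v\le4d(j,v)$. Lemmas~\ref{lem:backup} and~\ref{lem:far} then give
\[
d(j,\psi(i))\le d(j,v)+2\Delta_v\le9d(j,v)\le45d(i,j).
\]
In either case $c_{\psi(i)j}\le45^pc_{ij}\le45^pT_a$. Since $\sigma_j\ge1/16$, the class $a$ load that is moved from $i$ to $\psi(i)$ is at most
\[
16\cdot45^p\sum_jc_{ij}x_{ija}\le16\cdot45^p\,T_ay_{ia}.
\]
Summed over all $i$, this is at most $16\cdot45^pT_ak_a$. An open facility receives mass at most $5$ from its own cell, by Lemma~\ref{lem:phi}. It also receives the mass of at most two closed cells, each of which is at most $4$. So its class $a$ load from this line is at most $16\cdot13\cdot45^pT_a=208\cdot45^pT_a$.

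Consider line~\ref{line:dep}, with $v\in Z$, $j\in D_v$ and $(u,a)\in G_v$. Here $f_{vua}>0$, so $u\ne v$ and $\theta_{vu}\le\Lambda T_a$. As $\Delta_u,\Delta_v\le d(u,v)$,
\[
d(j,\host(u))\le\Delta_v/4+d(v,u)+2\Delta_u\le4d(u,v).
\]
Thus the cost of this pair is at most $4^p\theta_{vu}\le4^p\Lambda T_a$. By part 2 of Lemma~\ref{lem:select}, the load that the dependents of $v$ create through $(u,a)$ is at most
\[
w_v\cdot2\pi_v(u,a)\cdot4^p\theta_{vu}=2\cdot4^p\Lambda T_a\cdot\alpha_v(u,a).
\]
By part 3, the sum of this over $v$ is at most $66\cdot4^p\Lambda T_a$. An open facility is the host of at most three centers $u$, so its class $a$ load from this line is at most $198\cdot4^p\Lambda T_a$. If we instead sum over $u$ for a fixed $v$, we get at most $2\cdot4^p\Lambda T_ak_a\beta_v(a)$. By part 4, the total class $a$ load from this line is then at most $66\cdot4^p\Lambda T_ak_a$.

All three conditions therefore hold with the constant
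\[
208\cdot45^p+198\cdot4^p\Lambda=208\cdot45^p+51084\cdot32^p\le\kappa .\qedhere
\]
\end{proof}

If Algorithm~\ref{alg:gather} returns a single center $v$, then no cell has to be closed, because $s_v=\lceil y(F)/4\rceil\le k$. In that case we take $Z=\emptyset$ and $S=S_v$. Only line~\ref{line:base} applies, with $\psi=\varphi$, and the proof of Lemma~\ref{lem:route} holds without any use of backups or of $\Ext(V,y)$.

\section{Algorithms for Minimum Load Clustering and Its Variants}\label{sec:all}
It remains to find a point of $\LP(\Pi)$ for which the extended system of its own centers is feasible.

\begin{lemma}\label{lem:main}
There is a deterministic polynomial time algorithm which, given a profile $\Pi$, either correctly reports that no solution fits $\Pi$, or returns a solution whose load vector $L$ satisfies $\Top_\ell(L)\le4\kappa B_\ell(\Pi)$ for all $\ell\in[k]$.
\end{lemma}
\begin{proof}
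Let $Q$ be the set of points $(x,y)\in\LP(\Pi)$ such that $\Ext(V,y)$ is feasible for every center set $V$. By Lemma~\ref{lem:valid}, $Q$ is nonempty if some solution fits $\Pi$.

For a fixed $V$, write $\Ext(V,y)$ as $M\omega\le h+M'y$, $\omega\ge0$, where $\omega=(z,q,f)$. The data $M,M',h$ depend only on the input, $\Pi$ and $V$, and have polynomial encoding length. By Farkas' lemma, the system is feasible if and only if
\begin{equation}\label{eq:cut}
\mu^\top(h+M'y)\ge0
\end{equation}
for every vertex $\mu$ of the polytope $\{\mu\ge0\mid\mu^\top M\ge0,\ \mathbf 1^\top\mu=1\}$. This polytope does not depend on $y$, and its vertices have polynomial encoding length. So $Q$ is a polytope described by inequalities of polynomial encoding length. Moreover, if $\Ext(V,y)$ is infeasible, then linear programming finds a vertex $\mu$ which violates \eqref{eq:cut}.

Run the algorithm of Theorem~\ref{thm:ellipsoid} on $Q$, and answer a query $(x,y)$ as follows. If it violates a constraint of $\LP(\Pi)$, return that constraint. Otherwise run Algorithm~\ref{alg:gather} to obtain $V$. If $|V|\ge2$, then $V$ is a center set by Lemma~\ref{lem:cells}. If in addition $\Ext(V,y)$ is infeasible, return a violated inequality \eqref{eq:cut}. In all remaining cases, stop and keep $(x,y)$.

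Until we stop, every answer is one that a separation oracle for $Q$ could give. Hence, after polynomially many steps, we have stopped, or have learned that $Q$ is empty, or have been given a point of $Q$. If $Q$ is empty, report that no solution fits $\Pi$. In the other two cases we hold a point of $\LP(\Pi)$ for which $|V|=1$ or $\Ext(V,y)$ is feasible. Section~\ref{sec:close} turns it into a set $S$ of at most $k$ facilities with a $\kappa$-bounded fractional assignment. Lemma~\ref{lem:assign} completes the proof.
\end{proof}

\begin{theorem}\label{thm:list}
A deterministic polynomial time algorithm computes a list of solutions with the following property. For every solution, with load vector $L^*$, some solution in the list has a load vector $L$ with $\Top_\ell(L)\le\gamma_p\cdot\Top_\ell(L^*)$ for all $\ell\in[k]$.
\end{theorem}
\begin{proof}
A solution with all loads zero exists if and only if the clients occupy at most $k$ distinct locations and each of these has a facility at distance zero. If so, this solution alone is a suitable list. Otherwise, run Lemma~\ref{lem:main} on every profile from Lemma~\ref{lem:profiles} and list the solutions returned. The solution with load vector $L^*$ fits one of these profiles with $B_\ell(\Pi)\le10\Top_\ell(L^*)$ for all $\ell$. For that profile we obtain a solution with $\Top_\ell(L)\le40\kappa\Top_\ell(L^*)$, and $40\kappa\le\gamma_p$.
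\end{proof}

\begin{theorem}\label{thm:norm}
For every monotone symmetric norm $g$ given by an evaluation oracle, a deterministic polynomial time algorithm finds a solution whose load vector has $g$-norm at most $\gamma_p$ times the optimum. In particular, minimum load $k$-clustering has a $\gamma_1$-approximation algorithm which opens at most $k$ facilities.
\end{theorem}
\begin{proof}
Return the solution of smallest $g$-norm in the list of Theorem~\ref{thm:list}. Let $L^*$ be an optimal load vector, and let $L$ be the listed load vector which the theorem provides for it. Fact~\ref{fac:fan}, applied to $L$ and $\gamma_pL^*$, gives $g(L)\le\gamma_pg(L^*)$. The last statement is the case $p=1$, $g=\ell_\infty$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:profiles}}\label{app:profiles}
Let $A=\lceil\log_2k\rceil+1$. We list all profiles of the following form.
\begin{itemize}
\item $T_1=2^hc_{ij}$ for some $c_{ij}>0$ and some integer $0\le h\le\lceil\log_2n\rceil$, and $T_a=T_1/2^{a-1}$.
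\item $k_1\le\dots\le k_A=2^{A-1}$, and each $k_a$ is a power of two.
\end{itemize}
There are at most $4^A=O(k^2)$ such sequences $(k_a)$, so the list has polynomial size.

Take a solution with load vector $L^*\ne0$, and let $\lambda$ be its largest load. This load lies between $c_{ij}$ and $nc_{ij}$, where $i$ is a facility with that load and $j$ is its most expensive client. So one of the listed values satisfies $\lambda\le T_1<2\lambda$. For $a<A$, let $n_a$ be the number of loads greater than $T_a/2$. Then $1\le n_1\le n_2\le\dots\le k$. Let $k_a$ be the least power of two which is at least $n_a$. This defines a listed profile $\Pi$.

Give each open facility the largest class $a$ for which its load is at most $T_a$. A facility of class $a<A$ has load greater than $T_a/2$, so there are at most $n_a\le k_a$ of them. There are at most $k\le k_A$ facilities of class $A$. Hence the solution fits $\Pi$.

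The intervals $(T_a/4,T_a/2]$ are disjoint. Therefore
\[
\Top_\ell(L^*)=\int_0^\infty\min\big(\ell,|\{i\mid L^*_i>t\}|\big)\,dt\ \ge\ \sum_{a<A}\frac{T_a}4\min(\ell,n_a).
\]
Using $k_a\le2n_a$ for $a<A$, and $T_Ak_A=T_1<2\lambda\le2\Top_\ell(L^*)$, we obtain
\[
B_\ell(\Pi)\le2\sum_{a<A}T_a\min(\ell,n_a)+T_Ak_A\le10\Top_\ell(L^*).
\]
\hfill\qed

\section{Proof of Lemma~\ref{lem:assign}}\label{app:assign}
Let $\xi_{ij}=\sum_a\xi_{ija}$. Define the fractional loads $R_i=\sum_jc_{ij}\xi_{ij}$ and the client costs $P_j=\sum_ic_{ij}\xi_{ij}$. Each of the vectors $R$ and $P$ is a sum of $A$ nonnegative vectors, one for each class. By Definition~\ref{def:bounded}, the vector of class $a$ has all entries at most $\kappa T_a$ and has sum at most $\kappa T_ak_a$. For the entries we use condition 2 in the case of $R$ and condition 1 in the case of $P$. Hence
\[
\Top_\ell(R)\le\kappa B_\ell(\Pi)\qquad\text{and}\qquad\Top_\ell(P)\le\kappa B_\ell(\Pi).
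\]
Set $\xi_{ij}$ to zero whenever $c_{ij}>2P_j$. By Markov's inequality each client keeps at least half of its assignment, and we rescale what it keeps to sum to $1$. Now facility $i$ has fractional load at most $2R_i$.

Apply Theorem~\ref{thm:gap}. A facility $i$ which receives any client gets load at most $2R_i+2P_{j(i)}$, where $j(i)$ is its most expensive client. The clients $j(i)$ are distinct, so
\[
\Top_\ell(L)\le2\Top_\ell(R)+2\Top_\ell(P)\le4\kappa B_\ell(\Pi).
\]
\hfill\qed

\end{document}
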